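# Uniqueness of positive solutions of cubic Schrödinger systems in dimensions one and two, and its failure in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** In dimensions one and two, we prove that every positive solution of an attractive cubic Schrödinger system is, up to symmetries, the unique minimizer of the energy with its masses. The number of components, the positive couplings and the masses are arbitrary, and radial traps are allowed. For two components with $\beta^2\le\mu_1\mu_2$ we deduce uniqueness and nondegeneracy at arbitrary frequencies (except when $\mu_1=\mu_2=\beta$), and we find the exact existence range. This solves Sirakov's problem in that regime. The condition $\beta^2\le\mu_1\mu_2$ is sharp for uniqueness. In dimension three we show that uniqueness fails even for $\beta<\min\{\mu_1,\mu_2\}$.

## 1. Introduction

Luo, Wei, Yang and Zhen [LWYZ] studied normalized solutions of a quadratic perturbation of the system

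$$-\Delta u+\lambda_1u=\mu_1u^3+\beta uv^2,\qquad -\Delta v+\lambda_2v=\mu_2v^3+\beta u^2v\qquad\text{in }\mathbb R^N,\tag{1.1}$$

where $\mu_1,\mu_2,\beta>0$. System (1.1) determines their critical mass threshold for $N=2$ and the limit of their excited states for $N=3$. We address the basic question about (1.1): the classification of its *positive solutions*, meaning those with $u,v>0$ and $u,v\in H^1$.

### Previous results

* **Equal frequencies.** Sirakov [S, Remark 2] conjectured uniqueness when $\lambda_1=\lambda_2$ and $\beta\notin[\min\mu_i,\max\mu_i]$. Wei and Yao [WY] proved this for $\beta>\max\mu_i$ and for $N=1$. After partial results [I, CZ], Chen, Liu, Wei and Yang [CLWY] settled the remaining case. They point out that their method depends on having two components and a common frequency.
* **Unequal frequencies.** To our knowledge, uniqueness was known only in perturbative regimes, such as small $\beta$ [I, WY] or, for $N=3$ and fixed couplings, extreme $\lambda_1/\lambda_2$ [BZZ]. Ambrosetti and Colorado [AC] gave sufficient conditions for existence. Finding the optimal existence range is known as Sirakov's open problem; see [S, Remark 4] and [WZZ].
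* **Prescribed masses.** For $N=1$, minimizers exist and form a stable set [NW]. For trapped attractive systems, uniqueness of minimizers has been studied for small masses [NTV] and, for $N=2$, near the collapse threshold [GLWZ]. We know of no uniqueness theorem for general masses and couplings.

### Results

Let $n\ge1$ and let $(b_{ij})$ be a symmetric $n\times n$ matrix with positive entries. We consider

$$-\Delta u_i+(\lambda_i+W_i)u_i=\Big(\sum_jb_{ij}u_j^2+g_i(u_i^2)\Big)u_i,\qquad i=1,\dots,n,\tag{1.2}$$

under two standing assumptions.

* Each $W_i$ is continuous, radial and nondecreasing, with $W_i(0)=0$.
* Each $g_i$ is either zero, or a strictly concave $C^1$ function on $[0,\infty)$ of polynomial growth with $g_i(0)=g_i'(0)=0$.

The system is *pure* if all $W_i$ and $g_i$ vanish. In that case the *dilation* $u\mapsto\ell u(\ell\,\cdot)$ maps solutions to solutions and replaces $\lambda$ by $\ell^2\lambda$.

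Solutions are taken in $\mathcal H=\{u\in H^1(\mathbb R^N;\mathbb R^n):\int W_iu_i^2<\infty\text{ for all }i\}$. The *masses* of $u$ are the numbers $\int u_i^2$. With $G_i(t)=\int_0^tg_i$, put

$$K(u)=\sum_i\int|\nabla u_i|^2,\qquad P(u)=\sum_{i,j}b_{ij}\int u_i^2u_j^2,$$

$$E(u)=K(u)-\tfrac12P(u)+\sum_i\int\big(W_iu_i^2-G_i(u_i^2)\big).$$

**Theorem 1 (prescribed masses).** Let $N\in\{1,2\}$.

(a) Every positive solution of (1.2) minimizes $E$ among all functions in $\mathcal H$ with the same masses.

(b) Two positive solutions with the same masses, and possibly different frequencies, coincide up to symmetries. The symmetries are translations if all $W_i$ vanish, and also dilations if $N=2$ and the system is pure.

(c) Suppose the system is pure. For every $m\in(0,\infty)^n$ there is exactly one positive solution $(\lambda,u)$, up to translation and dilation, whose masses are proportional to $m$.

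Thus the positive solutions of a pure system, modulo symmetries, are parametrized by an open simplex.

**Theorem 2 (prescribed frequencies).** Let $N\in\{1,2\}$, let all $g_i$ vanish, and let $(b_{ij})$ be positive definite. For every $\lambda\in\mathbb R^n$, system (1.2) has at most one positive solution up to translation. In the pure case this solution is nondegenerate: the kernel of the linearized operator in $H^1(\mathbb R^N;\mathbb R^n)$ is spanned by $\partial_1u,\dots,\partial_Nu$.

Let $Q$ be the positive radial $H^1$ solution of $-\Delta Q+Q=Q^3$, and set

$$\Lambda(\tau)=-\inf\operatorname{spec}(-\Delta-\tau Q^2),\qquad\tau>0.$$

For $N\le2$, this function is positive, continuous and strictly increasing, with $\Lambda(1)=1$. For $N=1$ it equals $\frac14(\sqrt{1+8\tau}-1)^2$.

**Theorem 3 (Sirakov's problem).** Let $N\in\{1,2\}$.

(a) Assume $\beta^2\le\mu_1\mu_2$, and exclude the case $\mu_1=\mu_2=\beta$. For $\lambda_1,\lambda_2>0$, system (1.1) has a positive solution if and only if

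$$\Lambda(\beta/\mu_1)<\frac{\lambda_2}{\lambda_1}<\frac1{\Lambda(\beta/\mu_2)}.\tag{1.3}$$

The solution is unique up to translation, and nondegenerate.

(b) For every $\kappa_0>1$ there are parameters with $\beta^2=\kappa_0\mu_1\mu_2$ for which (1.1) has two positive solutions that are not translates of each other.

The sufficiency of (1.3) goes back to [AC]. The new statements in (a) are its necessity, uniqueness and nondegeneracy.

For $N=3$, define, as in [BZZ],

$$\tau_0=\inf_{\phi\in D^{1,2}(\mathbb R^3)\setminus\{0\}}\frac{\int|\nabla\phi|^2}{\int Q^2\phi^2}\in(0,1).$$

**Theorem 4 (dimension three).** Let $N=3$ and $0<\mu_1\le\mu_2$. For all sufficiently small $\alpha>0$, system (1.1) with

$$\beta=(\tau_0-\alpha)\mu_1,\qquad\lambda_1=1,\qquad\lambda_2=\alpha^4$$

has at least three positive radial solutions.

So the weak-coupling uniqueness theorem of [CLWY] extends to all frequencies in the plane, but not in space. We do not determine the exact number of solutions at fixed frequencies when $\beta^2>\mu_1\mu_2$, and we do not treat the quadratic coupling of [LWYZ].

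**Some consequences of Theorem 1.** The componentwise modulus of a constrained minimizer is a positive solution. Hence minimizers are unique up to symmetries and constant phases.

* Together with [NW], this shows that every positive solitary wave of (1.1) on the line is orbitally stable.
* For $N=2$, the constant $\inf K/P$ of [LWYZ], taken at given masses, has the critical value $1/2$ exactly when (1.1) has a positive solution with those masses (see §4).
* Taking $n=1$, $N=2$ and $g(t)=-t^2$, every positive planar cubic–quintic soliton is the unique minimizer with its mass. In particular the mass determines the frequency, as conjectured in [CS, LR].

**Method.** We compare two densities through the height function of Delgadino, Yan and Yao [DYY], who showed that attractive interaction energies are convex in this variable. Convexity of Sobolev seminorms in it was studied in [DV], and it was recently applied to scalar fractional Schrödinger equations on the line [JZZ]. Our observation is that, if each density $u_i^2$ is given its own height function, the whole energy of the system is convex when $N\le2$. We prove this in the form of a direct inequality with a remainder term. Theorem 4 comes from a zero-energy resonance of $-\Delta-\tau_0Q^2$.

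## 2. Symmetry and decay

Until §7 we assume $N\le2$. Call $w\in\mathcal H$ *regular* if each $w_i$ is radial, positive and $C^1$, with $\partial_rw_i<0$ for $r>0$.

**Lemma 5.** Let $u$ be a positive solution of (1.2). Then $\lambda_i+W_i(\infty)>0$. After a translation, needed only if all $W_i$ vanish, $u$ is regular and $C^2$. For some $c>0$,

$$\partial_ru_i\le-cu_i\ \text{ for large }r,\qquad u_i+|\partial_ru_i|\le Ce^{-cr}.\tag{2.1}$$

*Proof.* Elliptic regularity gives $u\in W^{2,p}_{\rm loc}$ for all $p<\infty$. Since $W_i\ge0\ge g_i$, we have $u_i\le(1-\Delta)^{-1}f_i$ for some $f_i\in L^2$. Hence $u_i\to0$ at infinity. If $\lambda_i+W_i(\infty)\le0$, then $u_i$ is superharmonic outside a ball. For $N\le2$ this is impossible for a positive function tending to zero.

We use moving planes (compare [BS]). Let $F_i(u)$ be the right side of (1.2). Take $\tau>0$, or any real $\tau$ if all $W_i$ vanish. Let $x^\tau$ be the reflection of $x$ in $\{x_1=\tau\}$, and put

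$$u^\tau(x)=u(x^\tau),\qquad d_i=(u_i-u_i^\tau)_+1_{\{x_1>\tau\}}.$$

The function $F_i$ increases in $u_j$ for $j\ne i$, and $DF(0)=0$. So on $\{d_i>0\}$,

$$F_i(u)-F_i(u^\tau)\le F_i(u)-F_i(u-d)\le\eta(x)|d|,$$

where $\eta$ is bounded, tends to zero at infinity and is independent of $\tau$. Also $W_i(x^\tau)\le W_i(x)$ there. Testing the difference of the equations with $d$ gives

$$\|d\|_{H^1}^2\le C\int_{B_R}|d|^2\le C\,|\{d\ne0\}\cap B_R|^{1/2}\|d\|_{H^1}^2,$$

with $C,R$ independent of $\tau$. Thus $d=0$ whenever this measure is small, in particular for $\tau\ge R$.

When $d=0$, the strong maximum principle and $b_{ij}>0$ leave two cases: either $u^\tau\equiv u$, or $u_i^\tau>u_i$ on $\{x_1>\tau\}$ for every $i$. In the second case Hopf's lemma gives $\partial_1u_i<0$ on the plane, and the estimate above lets us move the plane further.

The first case with $\tau>0$ forces $W_i(r+2\tau)=W_i(r)$, so all $W_i$ vanish. Hence, if some $W_i\not\equiv0$, the plane reaches the origin from every direction. If all $W_i$ vanish, then in every direction it stops at a plane of symmetry through the unique maximum point of $u_1$. In both cases $u$ is regular after the stated translation, and the radial equation shows that it is $C^2$.

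For large $r$ we have $\partial_r^2u_i\ge c^2u_i$. So $(\partial_ru_i)^2-c^2u_i^2$ decreases to zero, and $|\partial_ru_i(r)|\le u_i(r-1)$. This gives (2.1). ∎

## 3. The basic inequality

Fix a regular positive solution $u$ and a regular $w$ with the same masses. In this section radial functions are viewed as functions of the volume $A=|B_r|$, and a prime denotes $d/dA$. With $\kappa(A)=(\pi A)^{N-1}$,

$$|\nabla f|^2=4\kappa f'^2,\qquad\Delta f=(4\kappa f')'.$$

Put $\rho_i=u_i^2$, $\sigma_i=w_i^2$ and $\omega_i=|\nabla u_i|^2=\kappa\rho_i'^2/\rho_i$. We drop the index $i$ when possible.

The function $s_\rho(A)=A\rho(A)+\int_A^\infty\rho$ has derivative $A\rho'<0$, and it decreases from $\int\rho$ to $0$. Since the masses agree, $T=s_\sigma^{-1}\circ s_\rho$ is an increasing $C^1$ diffeomorphism of $(0,\infty)$. Define the positive functions

$$k=\sigma\circ T,\qquad X=\frac AT,\qquad Y=\frac k\rho,\qquad Z=X^2T'.$$

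Differentiating $s_\sigma\circ T=s_\rho$ and $X=A/T$ gives

$$k'=X\rho',\qquad Z=X-AX'.\tag{3.1}$$

Let $a=5-N\in\{3,4\}$ and

$$\mathcal R(X,Y,Z)=\frac{X^a}{YZ}+Y+Z+(a-3)-aX.$$

By the arithmetic–geometric mean inequality, $\mathcal R\ge0$. Equality means $X=Y=Z$ if $N=2$, and $X=Y=Z=1$ if $N=1$.

**Proposition 6.** We have

$$E(w)-E(u)\ge\sum_i\int_0^\infty\omega_i\,\mathcal R(X_i,Y_i,Z_i)\,dA.\tag{3.2}$$

If $E(w)=E(u)$, then either $w=u$, or $N=2$, the system is pure and $w$ is a dilation of $u$.

*Proof.* **Step 1: the energy in the new variables.** Substituting $T(A)$ for the volume variable and using (3.1), we get

$$\int|\nabla w_i|^2=\int_0^\infty\kappa(T)\frac{k'^2}{kT'}\,dA=\int_0^\infty\omega\frac{X^a}{YZ}\,dA.$$

The layer-cake formula reads $\sigma(t)=\int_0^\infty1_{\{t<T(A)\}}X|\rho'|\,dA$. The same formula with an extra factor $g(k)$ gives $G(\sigma(t))$. Since $TX=A$,

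$$\int\sigma_i\sigma_j=\iint\min\{AX_j(\tilde A),\,\tilde AX_i(A)\}\,|\rho_i'(A)|\,|\rho_j'(\tilde A)|\,dA\,d\tilde A,$$

$$\int W\sigma=\int_0^\infty X|\rho'|\Big(\int_0^TW\Big)dA,\qquad\int G(\sigma)=\int_0^\infty A|\rho'|\,g(k)\,dA.$$

The corresponding formulas for $u$ are obtained by putting $X=Y=Z=1$.

For a function $f$, write $\hat f(A)=\int_0^Af-Af(A)$. For $f\in C^1$ we have $\hat f'=-Af'$. We abbreviate $\widehat{g\circ\rho}$ to $\hat g$.

Bound the minimum above by its first entry when $A<\tilde A$, and by its second entry otherwise. This gives

$$\int\sigma_i\sigma_j-\int\rho_i\rho_j\le\int(X_j-1)|\rho_j'|\hat\rho_i+\int(X_i-1)|\rho_i'|\hat\rho_j.\tag{3.3}$$

Since $W$ is nondecreasing, $\int_A^TW\ge(T-A)W(A)$. Therefore

$$X\int_0^TW-\int_0^AW\ge(X-1)\hat W.\tag{3.4}$$

Since $g$ is concave,

$$-A|\rho'|\big(g(k)-g(\rho)\big)\ge-\hat g'\,(k-\rho).\tag{3.5}$$

By (3.3), $E(w)-E(u)\ge\sum_i\int_0^\infty D_i\,dA$, where

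$$D=\omega\Big(\frac{X^a}{YZ}-1\Big)+|\rho'|\Big[X\!\int_0^T\!W-\int_0^A\!W-A\big(g(k)-g(\rho)\big)-(X-1)\sum_jb_{ij}\hat\rho_j\Big].$$

Every term is integrable. For the last one, note that $X|\rho'|=|k'|$ is integrable and $\hat\rho_j$ is bounded.

Write the equation as $-\Delta u_i=Vu_i$, with $V=\sum_jb_{ij}\rho_j+g(\rho)-W-\lambda_i$. Then (3.1), (3.4) and (3.5) yield

$$D\ge\omega\mathcal R+\omega\big[(a-1)(X-1)+AX'-(Y-1)\big]+\rho'(X-1)(\hat V-\hat g)-\hat g'(k-\rho).\tag{3.6}$$

**Step 2: the linear terms are an exact derivative.** Put $q=-\kappa\rho'/\rho$ and $I(A)=\int_0^A\omega/\rho$. Then $q(0+)=0$ and $\omega=-q\rho'=\rho q^2/\kappa$. The equation for $u_i$ becomes

$$2q'-q^2/\kappa=V.$$

Integrating it gives $\hat V+I=2q-AV$. Differentiating $A\rho q^2/\kappa$ then gives

$$(A\omega)'=(2-N)\omega-A\rho'V=(a-1)\omega+\rho'(\hat V+I).$$

Since $(k-\rho)'=\rho'(X-1)$, inequality (3.6) is exactly

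$$D\ge\omega\mathcal R+\Psi',\qquad\Psi=A\omega(X-1)-(I+\hat g)(k-\rho).\tag{3.7}$$

**Step 3: boundary terms.** As $A\to0$, we have $\Psi\le Aq|k'|+o(1)$. Since $k'$ is integrable, $A|k'|\to0$ along a sequence. Hence $\liminf_{A\to0}\Psi\le0$.

For large $A$, (2.1) gives $k\le s_\rho/T\le CA\rho$. It also gives $u_i(r)\le Ce^{-c(r-|x|)}u_i(x)$ for $|x|\le r$, and therefore

$$\rho I=\int_{B_r}|\nabla u_i(x)|^2\frac{u_i(r)^2}{u_i(x)^2}\,dx\le CAe^{-2cr}.$$

Moreover $\hat g=O(A)$. Thus, as $A\to\infty$,

$$\Psi\ge-A\omega-(I+|\hat g|)(k+\rho)\longrightarrow0.$$

Integrating (3.7) now proves (3.2).

**Step 4: equality.** If $E(w)=E(u)$, then $\mathcal R\equiv0$ for each $i$, and equality holds in (3.3)–(3.5). From $X=Z$ and (3.1), each $X_i$ is constant. Equality in (3.3) requires $AX_j\le\tilde AX_i$ whenever $A<\tilde A$, for all $i,j$. So all the $X_i$ equal one constant $X$, and $\sigma_i(A)=X\rho_i(XA)$.

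If $X=1$, then $w=u$. If $X\ne1$, then $N=2$ and $w$ is a dilation of $u$. In that case equality in (3.4) makes $W_i$ constant between $A$ and $A/X$ for every $A$, so $W_i\equiv0$. Equality in (3.5) excludes strict concavity, so $g_i\equiv0$. ∎

## 4. Proof of Theorem 1

**Parts (a) and (b).** Let $u$ be a positive solution. By Lemma 5 we may assume it is regular. Let $w\in\mathcal H$ have the same masses.

Replacing each $w_i$ by the symmetric decreasing rearrangement of $|w_i|$ preserves the masses and does not increase $E$, by the Pólya–Szegő and Hardy–Littlewood inequalities. The rearranged function is a limit in $\mathcal H$ of regular functions with the same masses. To see this, replace $w_i$ by $(w_i-\varepsilon)_+$, convolve with a radial nonincreasing mollifier, add $\varepsilon u_i$, and renormalize.

Proposition 6 now gives (a). Part (b) follows from (a), Lemma 5 and the equality statement in Proposition 6.

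**Existence in (c).** For later use we allow $m$ to lie in the closed simplex $\{m_i\ge0,\ \sum m_i=1\}$. Define

$$\gamma(m)=\sup\Big\{P(w):K(w)\le1,\ \int w_i^2\le m_i\text{ for all }i\Big\}\in(0,\infty).\tag{4.1}$$

Radial nonincreasing functions that are bounded in $H^1$ satisfy $w_i\le C|x|^{-N/2}$, so they form a precompact set in $L^4$. Hence (4.1) has a nonnegative radial nonincreasing maximizer $w$. By mass-preserving scaling, $K(w)=1$, and $w$ maximizes $P/K^{N/2}$ under the mass bounds.

Put $u=(N\gamma(m)/4)^{-1/2}w$ and $U_i=\sum_jb_{ij}u_j^2\not\equiv0$. Each nonzero component satisfies $-\Delta u_i+\lambda_iu_i=U_iu_i$ for some $\lambda_i$, and is positive.

We claim that all the mass bounds are attained.

* If $0<\int w_i^2<m_i$, then $\lambda_i=0$. So $u_i$ is positive and superharmonic, hence constant, which is impossible.
* If $w_i=0$ and $m_i>0$, replace $w_i$ by $\varepsilon\phi$ and expand in $\varepsilon$. This gives $\int U_i\phi^2\le\int|\nabla\phi|^2$ for all $\phi\in C_c^\infty$. But for $N\le2$ there are cutoffs equal to $1$ on a given ball with arbitrarily small Dirichlet integral, a contradiction.

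Thus, if all $m_i>0$, then $u$ is a positive solution with masses $4m/(N\gamma(m))$.

**Uniqueness in (c).** For $N=1$, a dilation multiplies all masses by $\ell$, so (b) applies.

For $N=2$, a dilation preserves the masses and multiplies $E$ by $\ell^2$. By (a), $E$ therefore vanishes at every positive solution. Suppose a positive solution $\tilde u$ had $t$ times the masses of a positive solution $u$, with $t>1$. Then

$$0=E(\tilde u)\le E(\sqrt t\,u)=(t-t^2)K(u)<0,$$

which is absurd. So proportional masses are equal, and (b) applies. ∎

## 5. Proof of Theorem 2

We use only that $(b_{ij})$ is positive semidefinite and that every positive solution satisfies

$$\Gamma_u(c):=\int\sum_{i,j}b_{ij}\,c_iu_i^2\,c_ju_j^2>0\qquad\text{for all }c\in\mathbb R^n\setminus\{0\}.\tag{5.1}$$

**Uniqueness.** Let $S(w)=E(w)+\sum_i\lambda_i\int w_i^2$. For a positive solution $u$ and $t\in(0,\infty)^n$, put $t\cdot u=(\sqrt{t_i}\,u_i)_i$. Testing the $i$th equation with $u_i$ gives

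$$S(t\cdot u)=S(u)-\tfrac12\Gamma_u(t-\mathbf 1).$$

Let $\tilde u$ be another positive solution with the same $\lambda$. Choose $t$ and $\tilde t$ so that $t\cdot u$ has the masses of $\tilde u$, and $\tilde t\cdot\tilde u$ has the masses of $u$. By Theorem 1(a),

$$S(\tilde u)\le S(t\cdot u)\le S(u)\le S(\tilde t\cdot\tilde u)\le S(\tilde u).$$

Hence $t=\mathbf 1$, and Theorem 1(b) applies. A nontrivial dilation is excluded because it would change $\lambda$, whose entries are positive in the pure case.

**Nondegeneracy.** The linearized operator of the pure system is

$$(\mathcal L\phi)_i=-\Delta\phi_i+\Big(\lambda_i-\sum_jb_{ij}u_j^2\Big)\phi_i-2u_i\sum_jb_{ij}u_j\phi_j.$$

First consider an angular mode $l\ge1$. For $N=1$ this means odd functions, with $l=1$. The positive vector $\psi=-\partial_ru$ solves the equation of mode $1$. For a radial profile $f_i=\psi_ih_i\in C_c^\infty(0,\infty)$, the quadratic form of mode $l$ therefore equals

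$$\int_0^\infty\Big[\sum_i\psi_i^2(\partial_rh_i)^2+\sum_{i,j}b_{ij}u_iu_j\psi_i\psi_j(h_i-h_j)^2+\frac{l^2-1}{r^2}|f|^2\Big]r^{N-1}dr.$$

By density and Fatou's lemma, this expression is a lower bound for all profiles of finite energy. So the kernel in these modes is spanned by the translations.

Now let $\phi$ be radial with $\mathcal L\phi=0$. Then $\phi$ is smooth and bounded. Let $c_i=\int u_i\phi_i/\int u_i^2$ and $\phi^\perp=\phi-(c_iu_i)_i$. The function $\phi^\perp$ is tangent to the mass constraints, so Theorem 1(a) gives

$$0\le\langle\mathcal L\phi^\perp,\phi^\perp\rangle=-2\Gamma_u(c).$$

Hence $\int u_i\phi_i=0$ for every $i$.

The quotient $f_i=\phi_i/u_i$ satisfies

$$\partial_r(r^{N-1}u_i^2\partial_rf_i)=-2r^{N-1}u_i^2\sum_jb_{ij}u_j\phi_j.$$

Integrating from infinity shows that $\partial_rf_i$ decays exponentially. Also $\partial_rf_i=O(r)$ at the origin. We have $\Delta u_i(0)<0$, because $\sum_jb_{ij}u_j^2-\lambda_i$ is decreasing and must be positive somewhere. With (2.1), these facts give

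$$|\phi_i|\le Cu_i,\qquad|\partial_r\phi_i|\le C|\partial_ru_i|.$$

Thus, for small $\varepsilon$, the functions

$$w_i^\varepsilon=\frac{\|u_i\|_2}{\|u_i+\varepsilon\phi_i\|_2}(u_i+\varepsilon\phi_i)=u_i+\varepsilon\phi_i+O(\varepsilon^2)$$

form a regular competitor, and $E(w^\varepsilon)-E(u)=S(w^\varepsilon)-S(u)=o(\varepsilon^2)$.

By the implicit function theorem, the associated $X,Y,Z$ are smooth in $(\varepsilon,A)$ for $A>0$. Near $(1,1,1)$ we have $\mathcal R\ge c\,[(X-Y)^2+(X-Z)^2]$. Let a dot denote $\partial_\varepsilon$ at $\varepsilon=0$. Inequality (3.2) and Fatou's lemma give $\dot X=\dot Y=\dot Z$. By (3.1), this common value is a constant $\theta_i$.

Differentiating $\sigma(A/X)=Y\rho(A)$ in $\varepsilon$ now gives

$$\phi_i=\theta_i\Big(\frac{u_i}2+\frac rN\partial_ru_i\Big).$$

But $\phi_i/u_i$ is bounded, while $r\partial_ru_i/u_i\to-\infty$ by (2.1). So $\theta_i=0$ and $\phi=0$. ∎

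## 6. Proof of Theorem 3

For $m$ in the closed segment $\{m_1+m_2=1,\ m_i\ge0\}$, take $u$ and $U_i$ as constructed from (4.1). Define

$$\lambda_i=-\inf\operatorname{spec}(-\Delta-U_i)>0,\qquad f(m)=\lambda_2/\lambda_1.$$

When $m_i>0$, this $\lambda_i$ is the frequency of the positive component $u_i$. By Theorem 1(c), applied with $n=1$ at the endpoints, $f(m)$ does not depend on the choice of maximizer, and

$$f(1,0)=\Lambda(\beta/\mu_1),\qquad f(0,1)=1/\Lambda(\beta/\mu_2).$$

The function $f$ is continuous. Indeed, let $m^k\to m$. A subsequence of maximizers converges in $L^4$ to a function admissible for $m$. Conversely, if $w$ is admissible for $m$, then $(1-\varepsilon)w$ is admissible for $m^k$ when $k$ is large. So the limit is a maximizer and $\gamma(m^k)\to\gamma(m)$. The potentials $U_i$ then converge in $L^2$, and hence the lowest eigenvalues converge.

By Theorem 1(c), for every $\beta>0$, *the positive solutions of (1.1), modulo translations, correspond bijectively to the interior points $m$ with $f(m)=\lambda_2/\lambda_1$.*

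**(a)** Condition (5.1) is clear if $\beta^2<\mu_1\mu_2$. Suppose it fails and $\beta^2=\mu_1\mu_2$. Then $\mu_1c_1u^2+\beta c_2v^2\equiv0$ for some $c\ne0$, so $u/v$ is constant. The equations give $\lambda_1=\lambda_2$ and

$$\mu_1u^2+\beta v^2=\beta u^2+\mu_2v^2=\frac{\beta}{\mu_1}(\mu_1u^2+\beta v^2).$$

This is the excluded case $\mu_1=\mu_2=\beta$. So §5 applies and gives uniqueness and nondegeneracy.

It follows that $f$ is injective on the open segment, hence strictly monotone. Its range on the open segment is the open interval between its two distinct endpoint values.

It remains to order these values. Put $\tau_i=\beta/\mu_i$. We have just shown that $\Lambda(\tau_1)\Lambda(\tau_2)\ne1$ on the connected set $\{\tau_1,\tau_2>0,\ \tau_1\tau_2\le1\}\setminus\{(1,1)\}$. The product is less than $1$ when $\tau_1,\tau_2<1$, so it is less than $1$ on the whole set. This proves (1.3).

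**(b)** We have $\Lambda(\tau)\le\tau Q(0)^2$. The Gagliardo–Nirenberg inequality also gives $\Lambda(\tau)\le C\tau^{4/(4-N)}$. Hence $\Lambda(\tau)\Lambda(\kappa_0/\tau)\to0$ as $\tau\to0$. This product exceeds $1$ at $\tau=\sqrt{\kappa_0}$, so it equals $1$ for some $\tau$.

Choose $\beta/\mu_1=\tau$ and $\beta/\mu_2=\kappa_0/\tau$. Then $f(1,0)=f(0,1)$, so $f$ is not injective on the open segment. ∎

## 7. Proof of Theorem 4

Now $N=3$, and primes denote $d/dr$. By scaling we take $\mu_1=1$ and $\mu:=\mu_2\ge1$. Put $\beta=\tau_0-\alpha$ and $\nu=\alpha^2$, so that $\lambda_2=\nu^2$. All constants are independent of $\alpha$.

We use the following classical facts [K, W]. The function $Q$ satisfies $Q\le Ce^{-r}$, $Q'<0$ for $r>0$, and $Q''(0)<0$. The operator $L=-\Delta+1-3Q^2$ has exactly one negative eigenvalue and no radial kernel. By the Fredholm alternative, $L^{-1}$ is then bounded on continuous radial functions vanishing at infinity, both for the sup norm and for the norm $\sup e^{r/2}|\cdot|$.

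The infimum $\tau_0$ is attained by a positive radial function $\phi$ (see [BZZ]). It solves $-\Delta\phi=\tau_0Q^2\phi$ and is decreasing. Normalize it by $\phi(0)=1$. The function $\varphi=r\phi$ is concave and increases to a finite limit $\varphi_\infty$, with $\varphi'=O(e^{-r})$. Put

$$\xi=L^{-1}(Q\phi^2),\qquad c_0=\int_0^\infty Q^2\phi^2r^2dr,\qquad c_1=\int_0^\infty(\mu\phi^4+2\tau_0^2Q\phi^2\xi)\,r^2dr.$$

Since $LQ=-2Q^3$ and $L$ has only one negative eigenvalue, $L\ge0$ on $\{Q^3\}^\perp$. Splitting $\xi$ into a multiple of $Q$ and an element of $\{Q^3\}^\perp$ gives

$$\int Q\phi^2\xi=\langle L\xi,\xi\rangle\ge-\frac{(\int Q^2\phi^2)^2}{2\int Q^4}\ge-\frac12\int\phi^4.$$

As $\mu>\tau_0^2$, we get $c_1>0$. Fix $t_\pm$ with $0<t_-<\sqrt{c_0/c_1}<t_+$.

### Step 1: a one-parameter shooting problem

Let $\chi(v)=\min\{v^2,t_+^2\alpha\}$. For $t\in(0,t_+]$ we construct radial solutions of

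$$-\Delta u+u=u^3+\beta\chi(v)u,\qquad\Delta v=\big(\nu^2-\beta u^2-\mu\chi(v)\big)v,\qquad v(0)=t\sqrt\alpha.\tag{7.1}$$

Write $u=Q+h$, where $h$ lies in the set $\mathcal K$ of continuous radial functions with $|h|\le C_0\alpha e^{-r/2}$. Equip $\mathcal K$ with the sup metric.

The map $v\mapsto\chi(v)v$ has Lipschitz constant $O(\alpha)$. So, given $(h,t)$, the initial value problem for $y=rv$ has a unique global solution, and $|y''|\le C(e^{-r}+\alpha)|y|$. Apply Gronwall's inequality to $|y'|+|y|/4$, and likewise to differences of solutions. For small $\alpha$ this gives

$$|v|\le Ct\sqrt\alpha\,e^{r/4},\qquad|v-\tilde v|\le C\sqrt\alpha\,e^{r/4}\big(\|h-\tilde h\|_\infty+|t-\tilde t|\big).\tag{7.2}$$

Consequently, for $C_0$ large and then $\alpha$ small, the map

$$h\mapsto L^{-1}\big(3Qh^2+h^3+\beta\chi(v)(Q+h)\big)\tag{7.3}$$

sends $\mathcal K$ into itself and has Lipschitz constant $O(\alpha)$ in $(h,t)$. Its fixed point solves (7.1) and depends continuously on $t$.

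We also have $u>0$ and $u'\le0$. On any fixed ball this follows from $h=O(\alpha)$ and $\Delta h=O(\alpha)$, which give $h'=O(\alpha r)$. Outside a large fixed ball it follows from the maximum principle, since there $1-u^2-\beta\chi(v)>0$.

### Step 2: the shooting alternative

Define two open subsets of $(0,t_+]$:

$$\mathcal N=\{t:v\text{ has a zero}\},\qquad\mathcal P=\{t:\text{for some }r,\ v>0\text{ on }[0,r]\text{ and }v'(r)>0\}.$$

These sets are disjoint. Indeed,

$$\mathcal E=v'^2+(\beta u^2-\nu^2)v^2+2\mu\int_0^v\chi(s)s\,ds$$

is nonincreasing in $r$. If $t\in\mathcal P$, then at the last critical point of $v$ before $r$ we have $\Delta v\ge0$. There $\beta u^2-\nu^2\le-\mu\chi(v)$, which gives $\mathcal E<0$. But $\mathcal E\ge0$ at any zero of $v$.

Suppose $t\notin\mathcal N\cup\mathcal P$. Then $v$ is positive and nonincreasing, so $\chi(v)=v^2$. Its limit $v_\infty$ satisfies $v_\infty(\nu^2-\mu v_\infty^2)=0$. If $v_\infty>0$, then $z=r(v-v_\infty)\ge0$ satisfies $z''<-2\nu^2z$ for all $r>0$, contradicting Sturm comparison. So $v_\infty=0$ and $v$ decays exponentially. Thus $(u,v)$ is a positive solution of (1.1).

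It therefore suffices to show that $t_\pm\in\mathcal N$, and that $\mathcal P$ meets both $(0,t_-)$ and $(t_-,t_+)$. Connectedness then gives three values of $t$ outside $\mathcal N\cup\mathcal P$.

### Step 3: $t_\pm\in\mathcal N$

Fix $t\in\{t_-,t_+\}$ and write $v=t\sqrt\alpha\,\phi\,\zeta$. Then $\zeta(0)=1$ and

$$\varphi^2\zeta'(r)=\int_0^r\varphi^2H\zeta\,ds,\qquad H=\alpha^4+\alpha Q^2-\beta(u^2-Q^2)-\mu\chi(v).\tag{7.4}$$

Here $|H|\le\alpha^4+C\alpha e^{-r}+C\alpha\zeta^2(1+r)^{-2}$.

Let $r_1=\alpha^{-5/4}$. Suppose $|\zeta(s)|\le2+M\alpha s$ on $[0,r]$, with $r\le r_1$ and $M$ fixed. Then

$$\int_b^r|H\zeta|\,ds\le\frac{C\alpha}{1+b}+O_M(\alpha^{3/2})\qquad(0\le b\le r),\tag{7.5}$$

with $C$ independent of $M$. Take $M=C+1$. Since $\varphi$ increases, (7.4) and (7.5) give $|\zeta'|\le M\alpha$ on $[0,r]$ for small $\alpha$. By continuity, $|\zeta-1|\le M\alpha r$ on all of $[0,r_1]$.

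In particular $\zeta\to1$ locally uniformly as $\alpha\to0$. Hence $\chi(v)/\alpha\to t^2\phi^2$ boundedly and locally uniformly, and (7.3) gives $h/\alpha\to\tau_0t^2\xi$ uniformly. Insert these limits in (7.4), using (7.5) for the tail. We obtain

$$\frac{\zeta'}\alpha\to\frac{c_0-c_1t^2}{\varphi_\infty^2}\qquad\text{uniformly on }[\alpha^{-1/2},r_1].$$

Since $\alpha r_1\to\infty$, the function $y=rv=t\sqrt\alpha\,\varphi\zeta$ satisfies $|y|\le C\alpha^{1/4}$ on $[0,r_1]$, and

$$\frac{y(r_1)}{\alpha^{3/2}r_1}\to p,\qquad\frac{y'(r_1)}{\alpha^{3/2}}\to p,\qquad p:=\frac{t(c_0-c_1t^2)}{\varphi_\infty}.\tag{7.6}$$

For $t=t_+$ we have $p<0$. So $v$ vanishes before $r_1$, and $t_+\in\mathcal N$.

For $t=t_-$ we have $p>0$. Moreover $v>0$ on $[0,r_1]$, because $\zeta$ is close to $1$ up to $\alpha^{-1/2}$ and increasing afterwards. Put $\theta(s)=\alpha^{-3/2}v(\alpha^{-3/2}s)$ for $s\ge s_1=\alpha^{1/4}$. By (7.1) and (7.6), as long as $\theta$ stays bounded,

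$$\theta(s)=p+o(1)+\int_{s_1}^s\tilde s\Big(1-\frac{\tilde s}s\Big)\big(o(1)-\mu\theta^2\big)\theta\,d\tilde s,$$

with uniform error terms. By Gronwall's inequality, $\theta$ converges uniformly on bounded intervals to the radial solution of $-\Delta\Theta=\mu\Theta^3$ with $\Theta(0)=p$. This is a rescaled Lane–Emden function of index $3$, which is classically known to change sign. So $t_-\in\mathcal N$.

Since $y(\alpha^{-3/2}s)=s\theta(s)$, we obtain one more fact for $t=t_-$. There is $\delta>0$, independent of $\alpha$, such that $y$ exceeds $\delta$ before its first zero, at a radius $O(\alpha^{-3/2})$. We decrease $\delta$ so that $\mu\delta^2\le1/8$.

### Step 4: two points of $\mathcal P$

Let $R=1/\nu=\alpha^{-2}$, and define the open set

$$\mathcal S=\{t:\text{for some }r<R,\ y>0\text{ on }(0,r]\text{ and }y(r)>\delta\}.$$

By Step 3, $t_-\in\mathcal S$ and $t_+\notin\mathcal S$. By (7.2), sufficiently small $t$ do not belong to $\mathcal S$. So $\mathcal S$ has boundary points in both $(0,t_-)$ and $(t_-,t_+]$. It remains to show that every boundary point $t$ lies in $\mathcal P$; in particular, it then differs from $t_+$.

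For such $t$, continuous dependence gives a first radius $\bar r\le R$ with $y(\bar r)=\delta$, and $y\ge0$ on $[0,\bar r]$. Since zeros are simple, $y>0$ on $(0,\bar r]$. On this interval, (7.1) and (7.2) give

$$ry'-y=r^2v'\ge\nu^2\int_0^rsy\,ds-\varepsilon-\mu\int_0^r\frac{y^3}s\,ds,\qquad\varepsilon:=C\sqrt\alpha.\tag{7.7}$$

Let $r_0<\bar r$ be the first radius at which $y=8\varepsilon$. Then, for small $\alpha$,

$$\mu\int_0^{r_0}\frac{y^3}s\,ds\le C\alpha^{3/2}(1+\log R)\le\varepsilon.$$

So $ry'\ge\frac34y$ at $r_0$. As long as $sy'\ge y/2$ on $[r_0,r]$, with $r\le\bar r$, we have $y(r)\ge8\varepsilon$ and

$$\mu\int_{r_0}^r\frac{y^3}s\,ds\le\frac23\mu\,y(r)^3\le\frac{y(r)}{12}.$$

Then (7.7) improves the bound to $ry'\ge\frac23y$. By continuity, these estimates hold on all of $[r_0,\bar r]$. In particular $y'(\bar r)>0$. Since $t\notin\mathcal S$, this forces $\bar r=R$.

Finally, $y''\le\nu^2y$ on $[0,R]$, with $y(0)=0$ and $y(R)=\delta$. The maximum principle gives

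$$y(r)\ge\frac{\delta\sinh(\nu r)}{\sinh1}\ge\frac{\delta\nu r}{\sinh1}.$$

Inserting this in (7.7), we obtain, for small $\alpha$,

$$R^2v'(R)\ge\frac\delta{3\sinh1}-2\varepsilon-\frac\delta{12}>0.$$

Thus $t\in\mathcal P$. By Step 2, system (1.1) has three positive radial solutions with distinct values of $v(0)$. ∎
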